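\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{CP}}
\newcommand{\Rc}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}

\title[Dimension-free metric rigidity]{Dimension-free metric rigidity of manifolds with lower Ricci bounds and almost maximal volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a closed $m$-manifold with $\Rc\ge m-1$, whose volume is $1-\delta$ times that of the unit sphere, is within Gromov-Hausdorff distance $C\delta$ of the sphere, where $C$ is an absolute constant. The same estimate holds for K\"ahler manifolds, with projective space as the model. Thus the stability theorems of Colding and of Datar-Seshadri-Song hold uniformly in the dimension, and with a linear rate. The proof is a multiscale analysis of the heat kernel on the metric cone.
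\end{abstract}
\maketitle

\section{Introduction}

This paper concerns two classes of closed connected manifolds: Riemannian manifolds $(M,g)$ of dimension $m\ge2$ with
\begin{equation}\label{eq:ric}
\Rc\ge (m-1)g,
\end{equation}
and K\"ahler manifolds of complex dimension $n$ with
\begin{equation}\label{eq:kric}
\Rc\ge 2(n+1)g .
\end{equation}
The models are the unit sphere $S^m$ and $\PP^n$ with holomorphic sectional curvature $4$, of diameters $\pi$ and $\pi/2$. They maximize the volume in their classes, by theorems of Bishop and Zhang \cite{Z}. Colding \cite{Col} proved that in the first class almost maximal volume implies Gromov-Hausdorff closeness to the model, and Datar, Seshadri and Song \cite{DSS} proved this in the second. In both theorems the pinching required for a given accuracy depends on the dimension. So do the constant and the exponent in Aubry's quantitative version \cite{A} of Colding's theorem. By contrast, Li, Miao and Zhang \cite{LMZ} recently found the sharp pinching that forces a K\"ahler manifold to be biholomorphic to $\PP^n$, and it does not degenerate as $n\to\infty$. We show that metric rigidity is also uniform in the dimension.

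\begin{thm}\label{thm:main}
There is an absolute constant $C$, independent of $m$ and $n$, with the following properties.
\begin{enumerate}
\item If $M$ satisfies \eqref{eq:ric} and $\Vol(M)=(1-\delta)\Vol(S^m)$, then
$$d_{GH}(M,S^m)\le C\delta .$$
\item If $M$ is K\"ahler, satisfies \eqref{eq:kric} and $\Vol(M)=(1-\delta)\Vol(\PP^n)$, then
$$d_{GH}(M,\PP^n)\le C\delta .$$
\end{enumerate}
\end{thm}

Up to the value of $C$, the first estimate is optimal in every dimension. For $\delta<1/2$, the spherical join of $S^{m-2}$ with a circle of length $2\pi(1-\delta)$ has volume $(1-\delta)\Vol(S^m)$ and radius $\pi(1-\delta)$, so its distance to $S^m$ is at least $\pi\delta/2$. It bounds a convex subset of $S^{m+1}$, and hence is a limit of smooth manifolds satisfying \eqref{eq:ric}.

A ball of radius $1$ in $S^m$ carries an exponentially small fraction of the volume. The usual passage from integral estimates to distance estimates therefore loses an exponential factor. We work instead with heat kernel measures on the cone over $M$, which satisfy dimension-free inequalities. These measures locate a point to a fixed accuracy only at times of order $1/m$. So an error of size $\delta$ at each dyadic scale would still leave a factor $\log m$, and the main task is to sum the errors over scales. We first construct global harmonic coordinates on the cone. We then show that, along a straight line in these coordinates, the length lost at each scale is controlled by the entropy dissipated at that scale.

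Several ideas come from earlier work. Eigenfunctions were used in \cite{A} and by Wang and Zhao \cite{WZ} to produce, under a dimensional pinching, the diffeomorphism to $S^m$ whose existence is due to Cheeger and Colding \cite{CC}, following Perelman \cite{P}. Bounding the failure of splitting by the drop of the entropy is the idea of the sharp cone-splitting theorem of Cheeger, Jiang and Naber \cite{CJN}, and summing quadratic errors to control length goes back to Jones \cite{J}. The relation between the Nash entropy and the Fisher information in the base point is used in \cite{B,CK,Ge}. Lemma \ref{lem:convex} is an approximate form of the absolute monotonicity of $L^2$ growth, for which see \cite{LM}. The estimates of \cite{A,WZ,CC,CJN} depend on the dimension and are not used here.

We have not tried to optimize $C$. It would be interesting to know whether its best value in the Riemannian case is determined by the joins above.

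\section{Proof of the main theorem}

Both parts of Theorem \ref{thm:main} will follow from an equivariant statement.

\begin{thm}\label{thm:map}
There are absolute constants $\vep_0>0$ and $C$ such that, if $M$ satisfies \eqref{eq:ric} and $\Vol(M)=e^{-\vep}\Vol(S^m)$ with $\vep\le\vep_0$, then there is a diffeomorphism $F:M\to S^m$ with
$$|d(F(p),F(q))-d(p,q)|\le C\vep\qquad\text{for all }p,q\in M.$$
It is equivariant with respect to a continuous homomorphism $\mathrm{Isom}(M)\to O(m+1)$.
\end{thm}

We may assume $\vep>0$. Throughout, $C$ denotes an absolute constant. We write $\Psi$ for a quantity that tends to zero with $\vep$ when the auxiliary parameters are fixed, uniformly in $m$, $M$, the base point and the scale. Norms of tensors are Hilbert-Schmidt norms, and a quadratic form and its polarization share a name.

\subsection{The heat kernel of the cone}
Let $X$ be the metric cone over $M$, with vertex $o$, radial function $r$ and dimension $N=m+1\ge3$. Then $X^*=X\setminus\{o\}$ has $\Rc\ge0$, and $X$ is an $\mathrm{RCD}(0,N)$ space \cite{K}. Let $P_t=e^{t\Delta/2}$, with kernel $p_t$. For a base point $x$, which lies in $X^*$ unless stated otherwise, put
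$$\rho_t=p_t(x,\cdot)=e^{-f},\qquad \nu_{x,t}=\rho_t\,d\mathrm{vol},\qquad E=t\nabla^2f-g .$$
We often drop $x$ from the notation. Recall from \cite{BGL,S} that
\begin{equation}\label{eq:be}
|\nabla P_t\phi|\le P_t|\nabla\phi|,\qquad t|\nabla P_t\phi|^2(x)\le\Var_{\nu_t}\phi\le t\int|\nabla\phi|^2d\nu_t ,
\end{equation}
and that $\mathrm{Ent}_{\nu_t}\phi\le\frac t2\int\phi^{-1}|\nabla\phi|^2d\nu_t$ for $\phi>0$. Differentiating $\|P_{t-\tau}\phi\|_{L^{q}(\nu_\tau)}$ in $\tau$, with $q=1+c/\tau$, gives local hypercontractivity:
\begin{equation}\label{eq:hyp}
\|P_{t-\tau}\phi\|_{L^q(\nu_\tau)}\le\|\phi\|_{L^p(\nu_t)}\qquad\text{if }1<p<q,\quad \frac{q-1}{p-1}\le\frac t\tau .
\end{equation}
For $q<p<1$ and $\phi>0$ the inequality is reversed, under the same condition on $t/\tau$. Brownian motion $Y_t$ started in $X^*$ never reaches $o$. Hence for bounded Lipschitz $\phi$, smooth on $X^*$, we have the usual formula \cite{H}
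\begin{equation}\label{eq:damp}
dP_t\phi(x)=\mathbb E\,[d\phi(Y_t)\circ W_t],
\end{equation}
where the damped parallel transport $W_t$ has operator norm at most $1$.

We will integrate by parts against heat kernels, and this is justified as follows. Two-sided Gaussian bounds for $p_t$, and upper bounds for $|\nabla p_t|$, hold with an arbitrarily small loss in the exponent \cite{JLZ}, and the upper bounds extend to time derivatives in the standard way. So, on compact time intervals, the functions to which we apply Bochner's formula are $O(e^{\gamma r^2})$ for every $\gamma>0$, together with their gradients, their Laplacians and the gradients of their time derivatives. Bochner's formula with a Lipschitz cutoff gives the same growth for the integral over unit balls of
$$\Gamma_2(\phi):=|\nabla^2\phi|^2+\Rc(\nabla\phi,\nabla\phi).$$
Cutoffs at infinity, and cutoffs at $o$ with Dirichlet energy tending to zero, then leave no boundary terms. Only finiteness is used in this argument, so its constants may depend on $X$.

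A \emph{solution} on $[0,T]$ is a family $\phi_t=P_{T-t}\phi_T$. We set
$$Q_{x,t}(\phi)=\int|\nabla\phi_t|^2d\nu_{x,t},\qquad H_{x,t}(\phi)=\frac1t\Var_{\nu_{x,t}}\phi_t=\frac1t\int_0^tQ_{x,\tau}(\phi)\,d\tau,$$
$$\Theta_{\tau,t}(\phi)=P_{t-\tau}|\nabla\phi_t|^2-|\nabla\phi_\tau|^2=\int_\tau^tP_{t'-\tau}\Gamma_2(\phi_{t'})\,dt'.$$
At each point $\Theta_{\tau,t}$ is a nonnegative quadratic form, and $\int\Theta_{\tau,t}\,d\nu_\tau=Q_t-Q_\tau$. Thus $Q_t$ and $H_t$ are nondecreasing, and $H_t\le Q_t\le2H_{2t}$.

The volume hypothesis enters only through the two quantities
$$\sE_x(t)=\int\big(|E|^2+t^2\Rc(\nabla f,\nabla f)\big)d\nu_{x,t},\qquad D_t(x)=N-t\int|\nabla_x\log p_t(x,\cdot)|^2d\nu_{x,t}.$$
Both are nonnegative, the second by \eqref{eq:be}.

\begin{lem}\label{lem:ent}
For $0<\tau<t$,
$$\int_0^\infty\sE_x(t')\frac{dt'}{t'}\le2\vep,\qquad\int_\tau^tP_{t-t'}D_{t'}(x)\frac{dt'}{t'}\le2\vep .$$
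\end{lem}
\begin{proof}
The Nash entropy $\sN_t(x)=\int f\,d\nu_t-\frac N2\log(2\pi et)$ tends to $0$ as $t\to0$, and satisfies $(t\sN_t)''=-\sE_x(t)/2t$ by Ni's formula \cite{N}. Since
$$p_t(o,\cdot)=e^\vep(2\pi t)^{-N/2}e^{-r^2/2t},$$
scaling shows that $\sN_t(x)\to\sN_1(o)=-\vep$ as $t\to\infty$. By concavity, $\sN_t$ and $(t\sN_t)'$ take values in $[-\vep,0]$. This gives the first bound. In the base point, $(\partial_t-\frac12\Delta_x)\sN_t=-D_t/2t$. So the second integral equals $2(P_{t-\tau}\sN_\tau-\sN_t)(x)\le2\vep$.
\end{proof}

\subsection{Harmonic coordinates}
We call a function \emph{$\gamma$-convex} if it lies at most $\gamma$ above each of its chords.

\begin{lem}\label{lem:convex}
Fix $R>4$, and let $\phi$ be a solution on $[0,T]$ with $H_T<\infty$. Then $Q_t$ and $H_t$ are $\Psi H_T$-convex on $[T/R,T/4]$. In particular, for $T/R\le\tau\le t\le T/4$,
\begin{align}
H_t-H_\tau&\le\frac{4t}T(H_T-H_\tau)+\Psi H_T,\label{eq:H}\\
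Q_t-Q_\tau&\le\Big(\frac{8t}T+\Psi\Big)H_T.\label{eq:Q}
\end{align}
\end{lem}
\begin{proof}
Suppose first that $\phi$ is bounded and $|\nabla\phi|\le1$. We claim that for $y\in X^*$ and $\tau\ge2T$, the function $Q_{y,t}(\phi)$ is $C\sqrt{D_\tau(y)}$-convex on $[0,T]$.

Identify $T_yX$ with $\RR^N$. For an $\RR^N$-valued solution $u$ on $[0,\tau]$ put $A=du_0(y)$. If $u_\tau=\tau\nabla_y\log p_\tau(y,\cdot)$, then $\tr A=H_{y,\tau}(u)=N-D_\tau(y)$. Given $D>D_\tau(y)$, truncation therefore produces a bounded $u$ with $H_{y,\tau}(u)-2\tr A+N\le D$. The function $Q_{y,t}(u)-2\tr A+N$ is nondecreasing, equals $|A-I|^2$ at $t=0$, and has mean at most $D$ on $[0,\tau]$. So it takes values in $[0,2D]$ on $[0,T]$. If $\la_i$ are the singular values of $du_t$, then \eqref{eq:damp} gives $\tr A\le\int\sum\la_i\,d\nu_{y,t}$. Hence for $t\le T$,
$$\int\sum_i(\la_i-1)^2d\nu_{y,t}\le2D,\qquad\int\sum_i\Theta_{t,T}(u^i)\,d\nu_{y,t}\le2D .$$
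Let $\xi_t=du_t(\nabla\phi_t)$. By the first inequality, $\|\xi_t\|_{L^2(\nu_{y,t})}$ is within $\sqrt{2D}$ of $Q_{y,t}(\phi)^{1/2}$. Since $\Theta_{t,T}(\phi)\le1$, the Cauchy-Schwarz inequality gives
$$|P_{T-t}\xi_T-\xi_t|^2=\sum_i\Theta_{t,T}(\phi,u^i)^2\le\sum_i\Theta_{t,T}(u^i).$$
So $Q_{y,t}(\phi)^{1/2}$ is within $2\sqrt{2D}$ of the square root of $\int|P_{T-t}\xi_T|^2d\nu_{y,t}$. The last function is convex in $t$, because its derivative is $Q_{y,t}$ of a solution. As $0\le Q_{y,t}(\phi)\le1$, the claim follows.

Still with $|\nabla\phi|\le1$, let $T=1$ and $\kappa=\sqrt\vep$. By Lemma \ref{lem:ent} there is $\alpha\in(0,\kappa)$ with $P_\alpha D_{3-\alpha}(x)\le6\vep/\kappa$. Since
$$Q_{x,\alpha+t}(\phi)=\int Q_{y,t}(\phi_{\alpha+\cdot})\,d\nu_{x,\alpha}(y),$$
the claim shows that $Q_{x,t}$ is $C\vep^{1/4}$-convex on $[\kappa,1]$. Then $H_t=\int_0^1Q_{\la t}\,d\la$ is $(C\vep^{1/4}+\kappa R)$-convex on $[1/R,1]$.

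In general, normalize $T=4$, $H_T=1$ and $\phi_0(x)=0$. By \eqref{eq:hyp}, $\|\phi_{4/3}\|_{L^4(\nu_{4/3})}\le2$. Let $\tilde\phi$ be the solution whose final value is $\phi_{4/3}$ truncated at $\pm K$. On $[0,1]$ we have $|\nabla\tilde\phi|\le2K$ by \eqref{eq:be}, and $Q_t(\phi-\tilde\phi)\le C/K^2$. Apply the previous paragraph to $\tilde\phi/2K$, with $K=\vep^{-1/12}$. Finally, \eqref{eq:H} and \eqref{eq:Q} follow by using the chord over $[\tau,T/4]$.
\end{proof}

Let $\sH_t\subset L^2(\nu_t)$ consist of the functions of mean zero. For $\tau<t$ let
$$S_{\tau,t}=\sqrt{t/\tau}\,P_{t-\tau}:\sH_t\to\sH_\tau .$$
This is a contraction, since $\|S_{\tau,t}\phi\|^2/\|\phi\|^2=H_\tau/H_t$. Its adjoint is $S^*_{\tau,t}\psi=\sqrt{t/\tau}\,\psi_t$, where $\psi_t=P_{t-\tau}(\psi\rho_\tau)/\rho_t$. By \eqref{eq:hyp} and duality,
\begin{equation}\label{eq:adj}
\|\psi_{3\tau}\|_{L^4(\nu_{3\tau})}\le\|\psi\|_{L^2(\nu_\tau)} .
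\end{equation}
From now on $\Lambda=1024$.

\begin{lem}\label{lem:adj}
For a unit vector $\psi\in\sH_\tau$,
$$1-\|S^*_{\tau,\Lambda^3\tau}\psi\|^2\le5\big(1-\|S^*_{\tau,\Lambda\tau}\psi\|^2\big)+\Psi .$$
\end{lem}
\begin{proof}
Let $G(t)=t\|\psi_t\|^2$ and $\Delta_f=\Delta-\nabla f\cdot\nabla$. Suppose first that $|\psi_t|\le K$. From $\partial_t\psi=\frac12\Delta\psi-\nabla f\cdot\nabla\psi$ we obtain
$$\frac d{dt}\|\psi\|^2=-\|\nabla\psi\|^2,\qquad\frac{d^2}{dt^2}\|\psi\|^2=\|\Delta_f\psi\|^2+\int\nabla^2f(\nabla\psi,\nabla\psi)\,d\nu_t,$$
and therefore
$$(t\partial_t)^2G=t\|t\Delta_f\psi+\psi\|^2+t^2\int E(\nabla\psi,\nabla\psi)\,d\nu_t .$$
By scaling it suffices to estimate this at $t=1$. Put $\beta=\sE_x(1)^{1/2}$ and $q=\|\nabla\psi\|_{L^4}^2$. Integration by parts (as in \cite{LV}) and Bochner's formula give
$$q^2\le Kq\big(\|\Delta_f\psi\|+2\|\nabla^2\psi\|\big),\qquad\|\nabla^2\psi\|^2\le\|\Delta_f\psi\|^2+\beta q .$$
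So $q\le6K\|\Delta_f\psi\|+4K^2\beta$, and $\beta q\le\|\Delta_f\psi+\psi\|^2+CK^2(\beta+\beta^2)$. Thus
$$(t\partial_t)^2G\ge-CtK^2\big(\sE_x(t)^{1/2}+\sE_x(t)\big).$$

In general take $\tau=1$, truncate $\psi_3$ at $\pm K$, and subtract the mean. By \eqref{eq:adj} this changes $G$ by at most $C/K$ for $t\ge3$. By Lemma \ref{lem:ent}, with $K=\vep^{-1/6}$, the function $G$ is $\Psi$-convex in $\log t$ on $[3,\Lambda^3]$. It is also nonincreasing, so $G(\Lambda)-G(\Lambda^3)\le4(G(1)-G(\Lambda))+\Psi$.
\end{proof}

Let $\varphi_i$, $i\ge1$, be an orthogonal basis of nonconstant eigenfunctions of $M$, with eigenvalues $\alpha_i(\alpha_i+m-1)$, where $1\le\alpha_1\le\alpha_2\le\cdots$. The harmonic functions $r^{\alpha_i}\varphi_i$ are time-independent solutions. Fix $0<\eta\le10^{-3}$ and put
$$\sV=\mathrm{span}\{r^{\alpha_i}\varphi_i:\ \Lambda^{1-\alpha_i}\ge1-\eta\}.$$
Let $\Phi:X\to\sV^*$ be the evaluation map, and give $\sV^*$ the Euclidean norm dual to $Q_{o,1}$. We regard $\sV$ as a subspace of each $\sH_t$ through $\phi\mapsto\phi-\phi(x)$.

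\begin{lem}\label{lem:coord}
If $\vep$ is small in terms of $\eta$ only, the following hold.
\begin{enumerate}
\item $\dim\sV=N$, and $\Phi:X^*\to\sV^*\setminus\{0\}$ is a diffeomorphism. The image of the ray through $y\in M$ meets the unit sphere in one point $F(y)$, and $F:M\to S^m$ is a diffeomorphism.
\item $Q_{x,4t}\le(1+5\eta)H_{x,t}$ on $\sV$, for all $x$ and $t$.
\item If $\psi\in\sH_t$ is orthogonal to $\sV$, then $\|S^*_{t,\Lambda t}\psi\|\le\Lambda^{-1/4}\|\psi\|$.
\end{enumerate}
\end{lem}
\begin{proof}
Call a solution \emph{$\la$-slow at $t$} if $H_{t/\Lambda}\ge\la H_t>0$. Let $10/\Lambda\le\la\le1-\eta$. We claim that a solution which is $\la$-slow at $t$ is $\la$-slow at $t/\Lambda$. Normalize $H_t=1$, and put $p=H_{t/\Lambda}$ and $q=H_{t/\Lambda^2}$. By \eqref{eq:H},
$$(1-4/\Lambda)(p-q)\le4(1-\la)/\Lambda+\Psi .$$
If $q<\la p$, then $p-q>\la(1-\la)$. This gives $5\eta/\Lambda\le\Psi$, which is false for small $\vep$. The claim follows.

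Such a solution has $\nabla\phi_0(x)\ne0$. Otherwise smoothness at $x$ would give $H_\tau=O(\tau)$ as $\tau\to0$, whereas $H_{t/\Lambda^j}\ge(10/\Lambda)^jH_t$. In particular, a subspace of $\sH_t$ whose nonzero elements are $10/\Lambda$-slow has dimension at most $N$.

Call $t$ \emph{good} if $\sH_t$ has an $N$-dimensional subspace whose nonzero elements are $(1-\eta)$-slow at $t$. Small $t$ are good. Indeed, take as final values smooth compactly supported functions whose differentials at $x$ form a basis. Then $|\nabla P_t\phi|^2(x)\le H_{t/\Lambda}\le H_t\le P_t|\nabla\phi|^2(x)$, and both ends tend to $|\nabla\phi|^2(x)$.

We will use the elementary fact that $\|S\phi\|^2\ge\la\|\phi\|^2$ implies $\|S^*S\phi\|^2\ge\la\|S\phi\|^2$. Let $t$ be good and $\tau=t/\Lambda$. Then $\|S_{\tau,t}^*\psi\|^2\ge(1-\eta)\|\psi\|^2$ on an $N$-dimensional subspace of $\sH_\tau$. By Lemma \ref{lem:adj}, $\|S_{\tau,\Lambda^2t}^*\psi\|^2\ge(1-6\eta)\|\psi\|^2$ there. So there is an $N$-dimensional subspace of $\sH_{\Lambda^2t}$ on which $H_\tau\ge(1-6\eta)H_{\Lambda^2t}$. On it, \eqref{eq:H} gives
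$$H_{\Lambda t}-H_t\le(24\eta/\Lambda+\Psi)H_{\Lambda^2t}\le\eta H_{\Lambda t}.$$
Hence $\Lambda t$ is good, and so every $t$ is good.

By scaling, letting $t\to\infty$ is the same as letting $x\to o$ with $t=1$. The singular values of $S_{1/\Lambda,1}$ are continuous in $x$, since by the Gaussian bounds the kernel $\rho_{1/\Lambda}(y)^{1/2}p_{1-1/\Lambda}(y,z)\rho_1(z)^{-1/2}$ is continuous in $x$ with values in $L^2(X\times X)$. At $x=o$, separation of variables with Laguerre polynomials shows that their squares are the numbers $\Lambda^{1-\alpha_i-2k}$ and $\Lambda^{-1-2k}$, with $k\ge0$. Hence $\dim\sV\ge N$.

Now let $x\in X^*$ and $t>0$ be arbitrary, and let $0\ne\phi\in\sV$. Then $H_{\Lambda^jt}(\phi)=O((1-\eta)^{-j})$ as $j\to\infty$. So $\phi$ is $(1-2\eta)$-slow at $\Lambda^jt$ for infinitely many $j>0$, and therefore for all $j\in\mathbb Z$. In particular $d\phi(x)\ne0$. Thus $\dim\sV=N$ and $\Phi$ is a local diffeomorphism on $X^*$.

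In suitable orthonormal coordinates $\Phi(r,y)=(r^{\alpha_i}\varphi_i(y))_{i\le N}$. As $\partial_r\Phi\ne0$, the map $\Phi$ has no zeros on $X^*$, and $r\mapsto\Phi(r,y)$ crosses the unit sphere once, transversally. So $F$ is a local diffeomorphism from a closed connected manifold to $S^m$, hence a diffeomorphism. By homogeneity (1) follows. Part (2) follows from $Q_{4t}\le2H_{8t}-H_{4t}$ and $H_{8t}\le H_t/(1-2\eta)$.

For (3), let $\|\psi\|=1$, and consider the nonnegative form $J(\xi)=\|\xi\|^2-\|S^*_{t,\Lambda t}\xi\|^2$. On $\sV$ we have $J(\xi)\le2\eta\|\xi\|^2$. By the Cauchy-Schwarz inequality, $J\le2\eta+J(\psi)$ on the unit sphere of $\sV\oplus\RR\psi$. This space has dimension $N+1$, so it contains a unit vector with $J>1-10/\Lambda$. Hence $\|S^*_{t,\Lambda t}\psi\|^2\le2\eta+10/\Lambda\le\Lambda^{-1/2}$.
\end{proof}

\subsection{Straight lines}
Take a line $v_0+sv$ in $\sV^*$ which misses the origin, and let $z_s=\Phi^{-1}(v_0+sv)$. A subscript $s$ will refer to the base point $z_s$. Define $u_{s,t}\in\sV$ by $Q_{s,t}(u_{s,t},\cdot)=v$, and set
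$$\sigma_{s,t}^2=v(u_{s,t}),\qquad\ell_{s,t}=\frac{\sqrt t}{\sigma_{s,t}},\qquad b_{s,t}=\log\frac{\sigma_{s,t}^2}{\sigma_{s,4t}^2},\qquad\sB_{s,t}=\sum_{i\in\mathbb Z}2^{-|i|/4}\,b_{s,4^it}.$$
Thus $\sigma_{s,t}$ is the norm of $v$ dual to $Q_{s,t}$. It increases to the speed $|\dot z_s|$ as $t\downarrow0$, and $b_{s,t}$ measures the loss of speed at scale $t$. By Lemma \ref{lem:coord}(2), $0\le b\le5\eta$ and $\sB\le C\eta$.

Fix $s$, and let $R=\max(\tau/t,t/\tau)$. On $\sV$ the forms $Q_\tau$, $H_\tau$ and $Q_t$ agree up to a factor $2R^{4\eta}$, and $|\log(\sigma_\tau^2/\sigma_t^2)|\le2R^{1/8}\sB_t$. Hence
\begin{equation}\label{eq:sigma}
|\sigma_\tau^2-\sigma_t^2|\le CR^{1/7}\sB_t\sigma_t^2 .
\end{equation}
For $\tau\ge t$, simultaneous diagonalization of $Q_t$ and $Q_\tau$ gives
\begin{equation}\label{eq:lin}
Q_t(u_t-u_\tau)\le\sigma_t^2-\sigma_\tau^2\le(Q_\tau-Q_t)(u_t)\le2R^{4\eta}(\sigma_t^2-\sigma_\tau^2).
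\end{equation}
For $\phi\in\sV$ we have $|\nabla\phi|\le P_{2t}|\nabla\phi|$, so by \eqref{eq:hyp},
\begin{equation}\label{eq:L4}
\|\nabla\phi\|_{L^4(\nu_t)}^2\le Q_{3t}(\phi)\le2Q_t(\phi).
\end{equation}
Finally, let $\psi_{s,t}=\partial_s\log p_t(z_s,\cdot)\in\sH_t$. It satisfies $\int\phi\,\psi_{s,t}\,d\nu_{s,t}=v(\phi)$ for $\phi\in\sV$.

\begin{lem}\label{lem:line}
Omitting the subscripts $s,t$, we have:
\begin{enumerate}
\item $\|t\psi-u+u(z_s)\|^2_{L^2(\nu)}\le Ct\sigma^2\sB$ and $\|\psi\|_{L^4(\nu)}\le C/\ell$.
\item $|\partial_s\ell|\le C$ and $Q(\partial_su)\le C\sigma^2\sB/\ell^2$.
\item There is an absolute $a_0\in(0,1/2)$ such that, for $|s'-s|\le a_0\ell_{s,t}$ and $\tau\ge t$, the forms $Q_{s',\tau}$ and $Q_{s,\tau}$ on $\sV$ agree up to a factor $2$. If also $\tau\ge6t$, then for every function $h$,
$$\|h\|_{L^{4/3}(\nu_{s,\tau})}\le C\|h\|_{L^2(\nu_{s',\tau})}.$$
\end{enumerate}
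\end{lem}
\begin{proof}
(1) Fix $s$. The vectors $\xi_\tau=\sqrt\tau\,\psi_{s,\tau}$ satisfy $S^*_{\tau,t}\xi_\tau=\xi_t$, and $\|\xi_\tau\|\le|\dot z_s|$ by \eqref{eq:be}. Write $\xi_\tau=\xi_\tau^\top+\xi_\tau^\perp$ with $\xi_\tau^\top\in\sV$ and $\xi^\perp_\tau\perp\sV$. Then $\hat\sigma_\tau:=\|\xi_\tau^\top\|$ is the norm of $v$ dual to $H_\tau$. Since $H_\tau$ is the average of $Q$ over $[0,\tau]$, for $\tau\le t$ we obtain from \eqref{eq:sigma}
$$\sigma_t^2\le\hat\sigma_\tau^2\le\frac1\tau\int_0^\tau\sigma_{t'}^2\,dt'\le\sigma_t^2\big(1+C(t/\tau)^{1/7}\sB_t\big).$$
The operator $S^*=S^*_{\tau,\Lambda\tau}$ preserves orthogonality to $\sV$. So the component of $S^*\xi_\tau^\top$ in $\sV$ is $\xi_{\Lambda\tau}^\top$, and its other component has squared norm at most $\hat\sigma_\tau^2-\hat\sigma_{\Lambda\tau}^2$. By Lemma \ref{lem:coord}(3), for $\Lambda\tau\le t$,
$$\|\xi^\perp_{\Lambda\tau}\|\le\Lambda^{-1/4}\|\xi_\tau^\perp\|+C(t/\tau)^{1/14}\sB_t^{1/2}\sigma_t .$$
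Iterating gives $\|\xi_t^\perp\|^2\le C\sB_t\sigma_t^2$. Therefore
$$t^{-1}\|t\psi-u+u(z_s)\|^2=\|\xi_t\|^2-2\sigma_t^2+H_t(u)\le\|\xi_t^\perp\|^2+\hat\sigma_t^2-\sigma_t^2\le C\sB_t\sigma_t^2 .$$
Also $\|\xi_t\|\le C\sigma_t$. Applying this at time $t/3$ and using \eqref{eq:adj} gives the $L^4$ bound.

(2) We have $\partial_sQ_{s,t}(\phi)=\int|\nabla\phi|^2\psi\,d\nu$. By (1) and \eqref{eq:L4},
\begin{equation}\label{eq:dQ}
|\partial_sQ_{s,t}(\phi)|\le CQ_{s,t}(\phi)/\ell_{s,t}.
\end{equation}
As $\partial_s\sigma^2=-(\partial_sQ)(u)$, this gives $|\partial_s\ell|\le C$. The right side of \eqref{eq:dQ} tends to zero as $t\to\infty$. So, with $\tau_k=4^kt$ and $\Theta_k=\Theta_{\tau_k,\tau_{k+1}}$, telescoping gives
$$(\partial_sQ_{s,t})(u,\phi)=-\sum_{k\ge0}\int\Theta_k(u,\phi)\,\psi_{s,\tau_k}\,d\nu_{s,\tau_k}.$$
The $k$-th term is at most $\|\Theta_k(u)\|_{L^1}^{1/2}\|\Theta_k(\phi)\|_{L^2}^{1/2}\|\psi_{s,\tau_k}\|_{L^4}$. By \eqref{eq:sigma}, \eqref{eq:lin}, \eqref{eq:L4} and (1),
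$$\|\Theta_k(u)\|_{L^1}\le C4^{k/5}\sB\sigma^2,\quad\|\Theta_k(\phi)\|_{L^2}\le C4^{k/5}Q(\phi),\quad\|\psi_{s,\tau_k}\|_{L^4}\le C2^{-k}/\ell .$$
The sum is therefore at most $C\sigma\ell^{-1}(\sB\,Q(\phi))^{1/2}$. Now use $Q(\partial_su,\phi)=-(\partial_sQ)(u,\phi)$.

(3) Note that $\ell_{s,\tau}\ge\ell_{s,t}$ for $\tau\ge t$. The first statement follows by integrating \eqref{eq:dQ}, using $|\partial_s\ell|\le C$. Integrating the bound for $\psi$ shows that, for small $a_0$, the measures $\nu_{s,\tau/6}$ and $\nu_{s',\tau/6}$ differ by at most $1/4$ on every set. Let $\|h\|_{L^2(\nu_{s',\tau})}=1$. The set $\{P_{5\tau/6}h^2\le4\}$ has $\nu_{s',\tau/6}$-measure at least $3/4$, hence $\nu_{s,\tau/6}$-measure at least $1/2$. The reverse form of \eqref{eq:hyp} gives
$$\|h^2\|_{L^{2/3}(\nu_{s,\tau})}\le\|P_{5\tau/6}h^2\|_{L^{-1}(\nu_{s,\tau/6})}\le8 .\qedhere$$
\end{proof}

\subsection{The loss of length at one scale}
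The next lemma is a dimension-free cone-splitting estimate. Its weight is chosen so that the error is linear in $\sE$.

\begin{lem}\label{lem:split}
Let $\rho=e^{-f}$ and $\rho'=e^{-f'}$ be the heat kernels based at $z,z'\in X^*$. Put $U=t(f-f')$ and $\mu=\rho\rho'/(\rho+\rho')$. For $T\ge4$, the solution $\phi$ with $\phi_T=U_T$ satisfies
$$\int\Theta_{1,4}(\phi)\,\mu_1\,d\mathrm{vol}\le28\int_1^T(\sE_z+\sE_{z'})\,dt .$$
\end{lem}
\begin{proof}
Let $\la=\rho'/(\rho+\rho')$ and $h=f-f'$. Then $\mu=\la\rho=(1-\la)\rho'$, $\nabla\log\la=(1-\la)\nabla h$, and
$$\Box\mu:=(\partial_t-\tfrac12\Delta)\mu=\la(1-\la)|\nabla h|^2\mu\ge0 .$$
Put $w=(\partial_t+\frac12\Delta)(tf)=f+t\Delta f-\frac t2|\nabla f|^2$, and define $w'$ in the same way. Commuting derivatives gives
$$\nabla w=\operatorname{div}E-E(\nabla f)-t\,\Rc(\nabla f).$$
The function $Z=U-\phi$ satisfies $(\partial_t+\frac12\Delta)Z=w-w'$, so
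$$\frac d{dt}\int|\nabla Z|^2\mu=\int\Gamma_2(Z)\mu+\int|\nabla Z|^2\Box\mu+2\int\nabla Z\cdot\nabla(w-w')\,\mu .$$
Integrating by parts,
$$\int\nabla Z\cdot\nabla w\,\mu=-\int\big(\langle E,\nabla^2Z\rangle+t\Rc(\nabla f,\nabla Z)+(1-\la)E(\nabla Z,\nabla h)\big)\mu .$$
We have $\mu\le\rho$ and $(1-\la)\mu/\la\le\rho$. The Cauchy-Schwarz inequality therefore gives
$$2\Big|\int\nabla Z\cdot\nabla w\,\mu\Big|\le\frac14\int\Gamma_2(Z)\mu+\frac12\int|\nabla Z|^2\Box\mu+6\sE_z .$$
The same holds for $w'$, with $\sE_{z'}$. Since $Z_T=0$, we conclude that
$$\int_1^T\!\!\int\Gamma_2(Z)\mu\le12\int_1^T(\sE_z+\sE_{z'})\,dt .$$
Also $\nabla^2U=E-E'$, so $\int\Gamma_2(U)\mu\le2(\sE_z+\sE_{z'})$. Hence $\int_1^T\!\int\Gamma_2(\phi)\mu$ is bounded by the right side in the lemma. Finally, $\mu$ is a concave homogeneous function of $(\rho,\rho')$, so $P_{t-1}\mu_1\le\mu_t$. The integral formula for $\Theta_{1,4}$ finishes the proof.
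\end{proof}

\begin{lem}\label{lem:key}
For every $\kappa>0$ there are $a\in(0,a_0]$, $T$, $\eta$, $C_\kappa$ and $\vep_0$, depending only on $\kappa$, such that the following holds if $\vep\le\vep_0$. Put $\sW_{s,t}=\int_t^{Tt}\sE_{z_s}(\tau)\,d\tau/\tau$ and $\ell=\ell_{s,t}$. Then $a|\partial_s\ell|\le1/2$ and
$$b_{s,t}\le\kappa\Big(\sB_{s,t}+\frac1{a\ell}\int_{s-a\ell}^{s+a\ell}\sB_{s',t}\,ds'\Big)+C_\kappa\big(\sW_{s,t}+\sW_{s+a\ell,t}+\sW_{s-a\ell,t}\big).$$
\end{lem}
\begin{proof}
After translating $s$ and rescaling $X$ and $v$, we may take $s=0$ and $t=\sigma_{0,1}=\ell=1$. Let $\bar\sB$ and $\bar\sW$ denote the two brackets in the statement. Take $T=4^k$ with $k\ge3$. Let $u=u_{0,1}-u_{0,1}(z_0)$, so that $u(z_s)=s$, and let $\Theta=\Theta_{1,4}$. By \eqref{eq:lin},
\begin{equation}\label{eq:b}
b_{0,1}\le2(1-\sigma_{0,4}^2)\le2\int\Theta(u)\,d\nu_{0,1}.
\end{equation}

For $\tau\in\{1,T\}$ put $\xi_{s,\tau}=\tau\psi_{s,\tau}-u+s$. Modulo constants, this is the sum of $\tau\psi_{s,\tau}-u_{s,\tau}$, $u_{s,\tau}-u_{0,\tau}$ and $u_{0,\tau}-u$. The first two terms are estimated by Lemma \ref{lem:line}, and the third by \eqref{eq:sigma} and \eqref{eq:lin}. Since $\sB_{s,\tau}\le\tau^{1/8}\sB_{s,1}$ and $\xi_{s,\tau}$ has mean zero, we get
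\begin{equation}\label{eq:xi}
\frac1a\int_{-a}^a\|\xi_{s,\tau}\|^2_{L^2(\nu_{s,\tau})}\,ds\le C\tau^{6/5}\bar\sB .
\end{equation}

Apply Lemma \ref{lem:split} with $z=z_0$ and $z'=z_a$, and denote its weight by $\mu^+$. Then $U_T=\int_0^aT\psi_{s,T}\,ds$. So, up to a constant, $\chi=\phi-au$ is the solution with final value $\int_0^a\xi_{s,T}\,ds$. By \eqref{eq:xi} and Lemma \ref{lem:line}(3), this final value has norm at most $CaT^{3/5}\bar\sB^{1/2}$ in $L^{4/3}(\nu_{0,T})$. By \eqref{eq:hyp}, $H_{0,T/3}(\chi)\le Ca^2T^{1/5}\bar\sB$. Now \eqref{eq:Q} gives
$$\int\Theta(\chi)\,d\nu_{0,1}\le Ca^2(T^{-1}+\Psi)T^{1/5}\bar\sB .$$
We have $a^2\Theta(u)\le2\Theta(\phi)+2\Theta(\chi)$. Repeating the argument with $z'=z_{-a}$ and the corresponding weight $\mu^-$, we obtain
\begin{equation}\label{eq:good}
\int\Theta(u)(\mu_1^++\mu_1^-)\,d\mathrm{vol}\le Ca^{-2}T\,\bar\sW+C(T^{-1}+\Psi)T^{1/5}\bar\sB .
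\end{equation}

It remains to replace the weight by $\nu_{0,1}$. Write $\rho^s=p_1(z_s,\cdot)$, and let $A$ be the set where both $\rho^a$ and $\rho^{-a}$ are less than $\rho^0/4$. Outside $A$ we have $\mu_1^++\mu_1^-\ge\rho^0/5$. Where $u\ge0$, the identity $\partial_s\log\rho^s=u-s+\xi_{s,1}$ gives
$$\partial_s\big(e^{s^2/4}\sqrt{\rho^s}\big)\ge-\tfrac12e^{s^2/4}|\xi_{s,1}|\sqrt{\rho^s}.$$
Hence $\sqrt{\rho^0}\le C\int_0^a|\xi_{s,1}|\sqrt{\rho^s}\,ds$ on $A\cap\{u\ge0\}$. Where $u\le0$ we argue in the same way on $[-a,0]$. Squaring and using \eqref{eq:xi},
$$\nu_{0,1}(A)\le Ca^2\bar\sB .$$

By \eqref{eq:sigma} and \eqref{eq:lin}, $(Q_{0,64}-Q_{0,1})(u)\le C\bar\sB$. So there is $\tau\in[16,64]$ with $\int\Gamma_2(u)\,d\nu_{0,\tau}\le C\bar\sB$. Let $c\le2$ be the mean of $|\nabla u|$ for $\nu_{0,\tau}$, and put $\zeta=P_{\tau-4}\big||\nabla u|-c\big|$. The Poincar\'e inequality in \eqref{eq:be}, together with \eqref{eq:hyp}, gives $\int\zeta^4d\nu_{0,4}\le C\bar\sB^2\le C\eta\bar\sB$. Moreover $|\nabla u|\le P_{\tau-4}|\nabla u|\le2+\zeta$, so $\Theta(u)\le P_3|\nabla u|^2\le9+9P_3\zeta^4$. Therefore
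$$\int_A\Theta(u)\,d\nu_{0,1}\le C(a^2+\eta)\bar\sB .$$
Combining this with \eqref{eq:b} and \eqref{eq:good},
$$b_{0,1}\le C\big(T^{-4/5}+T^{1/5}\Psi+a^2+\eta\big)\bar\sB+Ca^{-2}T\,\bar\sW .$$
Choose $T$ large, then $a$ and $\eta$ small, and then $\vep_0$ small.
\end{proof}

\subsection{Summing over scales}

\begin{proof}[Proof of Theorem \ref{thm:map}]
We apply Lemma \ref{lem:key} with a small absolute constant $\kappa$. It is chosen so that the two absorptions below are possible.

Let $\bar b\le5\eta$ be the supremum of $b_{s,t}$ over all lines, all $s$ and all $t$. Lemmas \ref{lem:key} and \ref{lem:ent} give $\bar b\le C\kappa\bar b+6C_\kappa\vep$, so $\bar b\le C\vep$. At a given point of $X^*$, the admissible directions $v$ are dense in $\sV^*$. Hence
\begin{equation}\label{eq:growth}
Q_{z,4t}\le e^{C\vep}Q_{z,t}\quad\text{on }\sV,\quad\text{for all }z\in X^*,\ t>0 .
\end{equation}

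We next compare different base points. Fix $0\ne\phi\in\sV$, and regard $Q_t=Q_{z,t}(\phi)$ as a function of $z$. We have $Q_{4\tau}-Q_\tau=P_{\tau/2}(Q_{7\tau/2}-Q_{\tau/2})$, and the bracket lies between $0$ and $C\vep Q_{\tau/2}$ by \eqref{eq:growth}. So \eqref{eq:be} and \eqref{eq:L4} give
$$|\nabla(Q_{4\tau}-Q_\tau)|\le C\vep\tau^{-1/2}Q_\tau,\qquad|\nabla Q_\tau|\le C\tau^{-1/2}Q_\tau .$$
Summing over $\tau=4^k$, $k\ge0$, we find $|\nabla\log Q_1|\le C\vep$. Thus
\begin{equation}\label{eq:top}
e^{-C\vep r(z)}Q_{o,1}\le Q_{z,1}\le e^{C\vep r(z)}Q_{o,1}.
\end{equation}
Since $|\nabla\phi|^2(z)\le Q_{z,1}(\phi)$, the map $\Phi$ is $(1+C\vep)$-Lipschitz on the convex set $\{r\le1\}$.

Now consider a segment $z_s$, $0\le s\le1$, of a line, and let $L$ be its length in $X$. Write $b_j,\sigma_j,\ell_j,\sB_j,\sW_j$ for the functions of $s$ obtained by setting $t=4^j$, and put $B_j=\int_0^1b_j\sigma_j\,ds$. Multiply the inequality of Lemma \ref{lem:key} by $\sigma_j$ and integrate over $[0,1]$. The maps $s\mapsto s\pm a\ell_j(s)$ have derivative in $[1/2,3/2]$. By Lemma \ref{lem:line}(3), $\sigma_j$ and $\ell_j$ change by at most a factor $2$ between $s$ and any $s'$ with $|s'-s|\le a\ell_j(s)$. Therefore
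$$B_j\le C\int_{-a\ell_j(0)}^{1+a\ell_j(1)}(\kappa\sB_j+C_\kappa\sW_j)\,\sigma_j\,ds .$$
On the two pieces outside $[0,1]$, the integral of $\sigma_j$ is at most $C2^j$, while $\sB_j$ and $\sW_j$ are at most $C\vep$. On $[0,1]$ we have
$$\int_0^1\sB_j\sigma_j\,ds\le\sum_i2^{-|i-j|/5}B_i,\qquad\sum_j\int_0^1\sW_j\sigma_j\,ds\le\vep L\log T\cdot C .$$
The second bound follows from Lemma \ref{lem:ent} and $\sigma_j\le|\dot z_s|$. Also $B_i\le\bar bL\le C\vep L$ for every $i$.

Let $B=\sum_{j<0}B_j$. Since $b_j\sigma_j$ is comparable to $\sigma_j-\sigma_{j+1}$, the sum $B$ is comparable to $L-\int_0^1\sigma_{s,1}\,ds$, and in particular is finite. Summing over $j<0$ gives $B\le C\kappa B+C_\kappa'\vep(L+1)$. Absorbing the first term, we conclude that
\begin{equation}\label{eq:length}
L\le(1+C\vep)\int_0^1\sigma_{s,1}\,ds+C\vep .
\end{equation}

Let $p,q\in\{r\le1\}$, and suppose that the line through $\Phi(p)$ and $\Phi(q)$ misses the origin. Take $z_0=p$ and $v=\Phi(q)-\Phi(p)$, so that $|v|\le3$. By \eqref{eq:top}, $\sigma_{s,1}\le e^{C\vep r(z_s)}|v|$. Apply \eqref{eq:length} to the initial subsegments. If one of them has length $L'\le4$, then $r\le5$ on it, and so $L'\le|v|+C\vep<4$. By continuity the whole segment has length at most $|v|+C\vep$. Such pairs $(p,q)$ are dense. Together with the Lipschitz bound, this proves
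\begin{equation}\label{eq:ball}
\big|\,|\Phi(p)-\Phi(q)|-d_X(p,q)\,\big|\le C\vep\qquad\text{for all }p,q\in\{r\le1\}.
\end{equation}

Identify $M$ with $\{r=1\}$. Taking $q=o$ in \eqref{eq:ball} gives $\big||\Phi|-1\big|\le C\vep$ on $M$. As $1\le\alpha_i\le2$ for $i\le N$, it follows that $|F-\Phi|\le C\vep$ on $M$. For $p,q\in M$ we have $d_X(p,q)=2\sin(d(p,q)/2)$, and the chordal distance on $S^m$ is given by the same formula. So \eqref{eq:ball} proves the required estimate whenever $d(p,q)\le\pi/2$ or $d(F(p),F(q))\le\pi/2$. In general, a midpoint in $M$ gives $d(F(p),F(q))\le d(p,q)+C\vep$, and the preimage of a midpoint in $S^m$ gives $d(p,q)\le d(F(p),F(q))+C\vep$.

Finally, the isometries of $M$ act on $\sV$, preserve $Q_{o,1}$, and commute with the dilations of $X$. Hence $F$ is equivariant.
\end{proof}

We can now deduce the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
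All the spaces involved have diameter at most $\pi$, so we may assume that $\delta$ is less than a small absolute constant. Part (1) is then immediate from Theorem \ref{thm:map}, since $\vep=-\log(1-\delta)\le2\delta$.

For (2), we use the theorem of Li, Miao and Zhang \cite{LMZ}: if $n\ge2$, \eqref{eq:kric} holds and $\Vol(M)>2(\frac n{n+1})^n\Vol(\PP^n)$, then $M$ is biholomorphic to $\PP^n$. This applies once $\delta<1/9$. For $n=1$ the same conclusion follows from the Gauss-Bonnet theorem. So the K\"ahler form satisfies $[\omega]=c[\omega_{\PP^n}]$, with $c^n=1-\delta$.

On the Hopf circle bundle $\hat M\to M$ there is then a connection form $\theta$ with $d\theta=2\omega$ and fibres of length $2\pi c$. Consider the Sasakian metric $g+\theta^2$. Its Ricci tensor equals $2n$ on the unit vertical vector, has no mixed terms, and equals $\Rc_g-2g$ on horizontal vectors \cite{BG}. Thus $\hat M$ satisfies \eqref{eq:ric} with $m=2n+1$, and
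$$\Vol(\hat M)=c^{n+1}\Vol(S^{2n+1})\ge(1-\delta)^2\Vol(S^{2n+1}).$$
Theorem \ref{thm:map} gives a diffeomorphism $F:\hat M\to S^{2n+1}$ which changes distances by at most $C\delta$, and which carries the circle action on $\hat M$ to an orthogonal action. This action is free, so all its weights are $\pm1$, and it is conjugate in $O(2n+2)$ to the Hopf action. Distances in both quotients are distances between orbits. Hence $F$ descends to a bijection $M\to\PP^n$ which changes distances by at most $C\delta$.
\end{proof}

\end{document}
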